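\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\ld}{\mathrm{ld}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\EE}{\mathbb E}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation*}{Notation}

\title{The optimal exponent for $L^p$ orbit equivalence of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Delabie, Llosa Isenrich and Tessera proved that nilpotent groups with isomorphic associated Carnot groups are $L^p$ orbit equivalent for some $p>1$. Their general exponent tends to $1$ as the nilpotency class grows. We prove that one can take any $p<1+1/e$, where $e<1$ is the larger of the Cornulier constants of the two groups. This holds for simply connected Lie groups and for finitely generated groups, and the bound is attained for every possible value of $e$.

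In particular, such groups are always $L^2$ orbit equivalent, and $2$ is the best exponent that does not depend on the groups. In class $s\geq 3$, the exponents valid for all pairs are exactly the $p<2+1/(s-1)$. The main tool is a multiscale procedure that smooths a bijection and its inverse at the same time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two compactly generated groups are \emph{$L^p$ orbit equivalent} if they admit free probability measure preserving actions with the same orbits, such that the word lengths of both cocycles are in $L^p$. The purpose of this paper is to find the exponents $p$ that are guaranteed for two nilpotent groups with the same asymptotic cone. The results are stated in Section \ref{sec:results}.

\begin{notation*}
We abbreviate orbit equivalence to OE and measure equivalence to ME. See \cite[Section 2]{DLT} for these notions. An $L^p$ OE gives an $L^p$ ME.
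\end{notation*}

\subsection{The converse of Austin's theorem}
Let $G$ be a simply connected nilpotent Lie group of class $s$, with Lie algebra $\mathfrak g$. Its associated Carnot group $\gr(G)$ has Lie algebra $\bigoplus_j\gamma_j(\mathfrak g)/\gamma_{j+1}(\mathfrak g)$. For a finitely generated virtually nilpotent group, the class, the Carnot group and the constant $e_G$ below are those of the Malcev completion of a torsion-free nilpotent subgroup of finite index.

By theorems of Austin \cite{Aus} and Pansu \cite{Pan}, nilpotent groups that are $L^1$ ME have isomorphic Carnot groups; see \cite[Appendix A]{DLT} for Lie groups. Delabie, Llosa Isenrich and Tessera \cite[Theorem 1.4]{DLT} proved a converse: groups with isomorphic Carnot groups are $L^p$ OE for some $p>1$.

Their exponent involves a constant introduced by Cornulier \cite{Cor}. Choose complements $V_j$ of $\gamma_{j+1}(\mathfrak g)$ in $\gamma_j(\mathfrak g)$. Consider the pairs $i<j$ such that some iterated bracket of homogeneous elements of total degree $i$ has a nonzero component in $V_j$, and take the largest ratio $i/j$, or $0$ if there is no such pair. The constant $e_G$ is the minimum of this number over all choices of complements. It vanishes exactly when $G$ is Carnot, and otherwise equals $i/j$ for some $2\leq i<j\leq s$.

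According to \cite[Theorem 1.11]{DLT}, the groups $G$ and $\gr(G)$ are $L^p$ OE for $p<s/(s-1+e_G)$, and for $p<1/e_G$ if their brackets differ only in the last term of the lower central series. The authors expect the second bound to hold in general, and they ask whether $1/e_G$ is the exact threshold. Obstructions for larger $p$ come from central extensions \cite[Theorem 1.13]{DLT} and, by work of L\'opez Neumann and Paucar \cite{LP}, from Betti numbers.

\subsection{The optimal exponent}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $G$ and $H$ be two simply connected nilpotent Lie groups, or two infinite finitely generated virtually nilpotent groups, with isomorphic associated Carnot groups. Then $G$ and $H$ are $L^p$ OE for every
\[
p<1+\frac1{\max(e_G,e_H)}.
\]
\end{theorem}

Thus the expected bound $1/e_G$ holds, and it is not the threshold for any non-Carnot group. The new bound cannot be improved, whatever the value of $e_G$. Let $L_m$ denote the model filiform group of dimension $m$.

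\begin{theorem}\label{thm:sharp}
For all integers $2\leq i<j$ there is a simply connected nilpotent Lie group $G$ of class $j$, with $e_G=i/j$, for which the following are equivalent:
\begin{enumerate}
\item $G$ and $\gr(G)$ are $L^p$ OE;
\item $G$ and $\gr(G)$ are $L^p$ ME;
\item $p<1+j/i$.
\end{enumerate}
Both groups have lattices, and the equivalence also holds for these. If $j<2i$, one can take for $G$ the central product of $L_{j+1}$ and $L_{i+1}$.
\end{theorem}

Since $e_G\leq 1-1/s$, the two theorems together give the following.

\begin{corollary}
Two simply connected nilpotent Lie groups, or two infinite finitely generated virtually nilpotent groups, are $L^2$ OE if and only if their Carnot groups are isomorphic. For $s\geq3$, all pairs of class $s$ with isomorphic Carnot groups are $L^p$ OE if and only if $p<2+\frac1{s-1}$. In particular, no exponent larger than $2$ works in every class.
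\end{corollary}

Theorem \ref{thm:main} has content even for two lattices of one group, since these need not be bilipschitz equivalent \cite{Bur}. We do not determine the threshold of every individual pair; see Section \ref{sec:questions}.

\subsection{Smoothing an orbit equivalence}
We start from the F\o lner tilings of \cite{DKLMT,DLT}. Write $e=\max(e_G,e_H)$. At scale $r$, the resulting OE is bilipschitz except along the boundaries of tiles of diameter about $r^{1/e}$, where it jumps by $r$. These jumps contribute $r^{p-1/e}$ to the $p$-th moment. We spread each jump over a layer of thickness $r$, allowing singularities in codimension two. This costs about $r^{p-2}$ per unit volume, which lowers the contribution to $r^{p-1-1/e}$.

For a map in one direction, such singularities come from the projection argument of Federer--Fleming \cite{FF} and Hardt--Lin \cite{HL}. That argument destroys injectivity, and our main task is to control a bijection together with its inverse. We replace bijections by doubly stochastic matrices whose rows and columns have connected supports, and refine these from large scales to small ones.

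The scheme is inspired by the use of partitions with isomorphic nerves in Anderson's characterisation of the Menger curve \cite{And}. It also uses pencils of curves in the sense of Semmes \cite{Sem}, and thick embeddings of graphs in the spirit of Kolmogorov and Barzdin \cite{KB}. The obstruction in Theorem \ref{thm:sharp} relies on Cantrell's theorem \cite{Can}, as does the one in \cite{DLT}. It is a quantitative relative of the results of Wenger--Young \cite{WY} and Z\"ust \cite{Zus} on maps to the Heisenberg group that factor through trees.

\subsection{Structure}
Section \ref{sec:tilings} describes the tilings. Section \ref{sec:reduction} deduces Theorem \ref{thm:main} from a statement about graphs, which is proved in Sections \ref{sec:networks} and \ref{sec:plans}. Section \ref{sec:obstruction} proves Theorem \ref{thm:sharp}, and Section \ref{sec:questions} lists what remains open.

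\subsection{Notation and conventions}
We write $f\lesssim g$ if $f\leq Cg$, and $f\simeq g$ if also $g\lesssim f$. The constant $C$ may change from line to line. It depends on the groups or graphs and on $p$, but not on any scale unless a subscript says so. Metrics on groups are right-invariant, $|g|$ is the word length, and $1/0=\infty$.

\section{F\o lner tilings and regular graphs}\label{sec:tilings}

Let $A$ be a countable set with nested partitions $A_0,A_1,\dots$. The members of $A_k$ are the \emph{cubes of level $k$}. We assume that they have $2^{kQ}$ points, and that any two points lie in a common cube. Fix an increasing sequence $O_n\in A_n$. The \emph{density} $\langle f\rangle$ of a bounded function $f$ on $A_k$ is the upper limit of its averages over the cubes contained in $O_n$. The density of a set is that of its indicator function.

A graph $X$ on $A$ induces graphs $X_k$ on $A_k$, in which two cubes are adjacent if they contain adjacent points.

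\begin{definition}
The graph $X$ is \emph{regular} if the following hold uniformly in $k$.
\begin{enumerate}[(R1)]
\item $X_k$ is connected, and its balls of radius $t\geq1$ have $\simeq t^Q$ vertices.
\item A cube of level $k+l$, seen in $X_k$, has diameter $\lesssim 2^l$. For $t\geq1$, the number of its vertices within distance $t$ of its complement is $\lesssim t2^{l(Q-1)}$.
\item Any two vertices $u,v$ of $X_k$ are joined by a random path of length $\lesssim d(u,v)$ that visits each $x$ with probability $\lesssim(1+d(x,\{u,v\}))^{1-Q}$. We call it a \emph{pencil}.
\item For every vertex $o$, the vertices of $X_k$ can be enumerated so that the $n$-th one is at distance $\lesssim n^{1/Q}$ from $o$ and its neighbours have rank $n+O(n^{1-1/Q})$.
\end{enumerate}
\end{definition}

By (R1) and (R2), the graph $X_{k+l}$ is uniformly quasi-isometric to $X_k$ rescaled by $2^{-l}$, and $(O_n)$ is a F\o lner sequence. Hence passing to a bounded neighbourhood of a set multiplies its density by a bounded factor. Erasing loops, we may take pencils to be simple paths.

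\subsection{The graph of a tiling}
Let $G$ be simply connected and nilpotent. Let $v_1,\dots,v_N$ be a basis of $\mathfrak g$ adapted to the lower central series, with degrees $d_1\leq\dots\leq d_N$, and let $Q=\sum d_i$. Put
\[
F_0=\Big\{\prod_i\exp(t_iv_i): 0\leq t_i<1\Big\},\qquad
F_k=\Big\{\prod_i\exp(n_i2^{(k-1)d_i}v_i): n_i\in\{0,\dots,2^{d_i}-1\}\Big\},
\]
and $T_n=F_0F_1\cdots F_n$. We use Guivarc'h's estimate \cite{Gui}: if $\|\exp\sum t_iv_i\|=\max|t_i|^{1/d_i}$, then $1+|g|\simeq1+\|g\|$. The next lemma is essentially \cite[Lemmas 4.3 and 4.4]{DLT}. We recall the argument in the form we need.

\begin{lemma}\label{lem:tiles}
The product map $F_0\times\dots\times F_n\to T_n$ is bijective, and $T_n$ has diameter $\lesssim2^n$. The proportion of $x\in T_n$ with $B(x,2^k)\not\subset T_n$ is $\lesssim2^{k-n}$.
\end{lemma}

\begin{proof}
The diameter bound follows from Guivarc'h's estimate, and the rest is clear if $G$ is abelian. Otherwise let $d=d_N\geq2$ and $z^t=\exp(tv_N)$, and argue by induction, using bars for the quotient by this central line. Elements of $T_n$ have the form $x=y_0\cdots y_nz^t$, where $y_l\in F_l$ does not involve $v_N$ and $0\leq t<2^{nd}$. This gives bijectivity.

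Let $l\geq k$ be least with $B(\bar y_0\cdots\bar y_l,2^k)\subset\bar T_l$. By induction, no such $l\leq m$ exists with probability $\lesssim2^{k-m}$. If $|g|\leq2^k$, then $gy_0\cdots y_l=y_0'\cdots y_l'z^{t'}$ with $|z^{t'}|\lesssim2^l$, so that $|t'|\lesssim2^{ld}$. Hence $B(x,2^k)\subset T_n$ unless $t$ is within $O(2^{ld})$ of $0$ or $2^{nd}$. The required proportion is thus $\lesssim2^{k-n}+\sum_{l\leq n}2^{k-l}2^{(l-n)d}\lesssim2^{k-n}$.
\end{proof}

For $k\geq1$, identify $F_k$ with the set of digits $(n_i)$. Choose a random sequence of digits $(c_k)_{k\geq1}$. Let $A$ be the set of sequences $x=(x_k)$ that agree with it eventually. A cube of level $k$ is obtained by fixing all digits after the $k$-th. Put
\[
\iota_G(x)=x_1\cdots x_n(c_1\cdots c_n)^{-1}\quad\text{for large }n.
\]
By Lemma \ref{lem:tiles}, the sets $T_n(c_1\cdots c_n)^{-1}$ almost surely exhaust $G$. The tiles $F_0\iota_G(x)$ then partition $G$, and each cube of level $k$ corresponds to a right translate of $T_k$. Let $X$ be the graph on $A$ that joins tiles at distance at most $1$.

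\begin{lemma}
The graph $X$ is regular.
\end{lemma}

\begin{proof}
A ball of radius $2^k$ meets boundedly many tiles of level $k$, by volume. So $X_k$ is uniformly quasi-isometric to $(G,2^{-k}d)$. This gives (R1), and (R2) follows from Lemma \ref{lem:tiles}.

For (R3), let $g$ and $g'$ be independent and uniform in two balls of radius $\simeq2^kt$, at distance $\lesssim 2^kt$ from each other. Write $g'g^{-1}=h_m\cdots h_1$ with $|h_i|\leq2^k$ and $m\lesssim t$, the factors depending only on $g'g^{-1}$. The pair $(g,g'g^{-1})$ has density $\lesssim(2^kt)^{-2Q}$, so each point $h_i\cdots h_1g$ has density $\lesssim(2^kt)^{-Q}$. The corresponding path in $X_k$ therefore visits a given vertex with probability $\lesssim t^{1-Q}$. Concatenate such paths, using balls of dyadically increasing radii around $u$ and then of decreasing radii around $v$.

For (R4), choose a point $g_x$ in each tile of level $k$, and order the tiles by $\|g_xg_o^{-1}\|$. The Baker--Campbell--Hausdorff formula gives $\|hg\|\leq\|g\|+C$ for $|h|\leq1$, and the volume of $\{\|g\|\leq t\}$ is proportional to $t^Q$. So a tile with $\|g_xg_o^{-1}\|=2^kt+O(2^k)$ has rank $ct^Q+O((1+t)^{Q-1})$, for a fixed $c>0$.
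\end{proof}

\subsection{Comparing two groups}
Suppose that $\gr(G)\cong\gr(H)$, and let $e\in(0,1)$ be at least $\max(e_G,e_H)$. The following is a form of \cite[Lemma 6.17]{Cor} and \cite[Lemma 6.1]{DLT}. We identify groups with their Lie algebras.

\begin{lemma}\label{lem:defect}
There is a linear isomorphism $\phi\colon G\to H$ that respects the lower central series, multiplies volumes by any prescribed factor, and has the following property, as does $\phi^{-1}$. If $R\geq1$, $|g_i|\leq R$ and $g_1\cdots g_n=1$, then $|\phi(g_1)\cdots\phi(g_n)|\leq C_nR^e$.
\end{lemma}

\begin{proof}
First let $H=\gr(G)$, and let $\phi$ be given by complements $V_j$ that realise $e_G$. The two products are the same linear combination of iterated brackets of homogeneous components of the $g_i$. A bracket of total degree $i$ has norm $\lesssim R^i$, and its values in the two algebras differ only in degrees $j\geq i/e$. So the $V_j$-components of the two products differ by $O(R^{ej})$, and Guivarc'h's estimate applies.

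The property holds for isomorphisms, including the dilations of $\gr(G)$. It is also stable under composition: apply the second map to the relation $\phi(g_1)\cdots\phi(g_n)h^{-1}=1$, where $|h|\lesssim R^e$. The lemma follows.
\end{proof}

Tile $H$ using the basis $\phi(v_i)$ and the same digits $(c_k)$. This gives a map $\iota_H\colon A\to H$ and a second regular graph $Y$ on $A$. Given $L\geq1$, call an edge of $X_k$ or of $Y_k$ \emph{stretched} if its ends are at distance more than $L$ in the other graph. Let $\Str_k\subset A_k$ be the set of ends of stretched edges.

\begin{proposition}\label{prop:stretched}
For $L$ large enough, $\langle\Str_k\rangle\lesssim2^{-k(1/e-1)}$.
\end{proposition}

\begin{proof}
For $x\in A$, let $g_n\in G$ and $h_n\in H$ be the products of the first $n$ digits. Lemma \ref{lem:defect} gives $d(\phi(g_n),\phi(g_{n-1})x_n)\lesssim2^{en}$, where the digit $x_n$ is read in $H$. By right invariance, $d(\phi(g_n),h_n)\lesssim\sum_{l\leq n}2^{el}\lesssim2^{en}$. Applying the lemma once more, we get
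\[
d(\iota_H(x),\iota_H(x'))\lesssim d(\iota_G(x),\iota_G(x'))+2^{en}
\]
whenever $x$ and $x'$ lie in one cube of level $n$. The same holds with $G$ and $H$ exchanged. So for large $L$, no edge of level $k$ inside a cube of level $\lfloor k/e\rfloor$ is stretched. Now apply (R2).
\end{proof}

\section{Orbit equivalences from bijections}\label{sec:reduction}

A subset of $A_k\times A_k$ has \emph{bounded range} if there is a constant $C$ such that, for each of its elements $(x,y)$, some $z$ satisfies $d_{X_k}(x,z)\leq C$ and $d_{Y_k}(y,z)\leq C$. We apply this term to graphs of bijections and to supports of matrices.

\begin{theorem}\label{thm:smoothing}
Let $X$ and $Y$ be regular graphs on $A$, with $Q\geq5$. Suppose that $\langle\Str_k\rangle\lesssim2^{-ak}$ for some $L$, and let
\[
2+\frac2{Q-2}\leq p<2+a.
\]
Then there is a constant $C$ with the following property. For each $\delta>0$ there is a bijection $\psi\colon A\to A$ of bounded range such that, for all $M\geq1$,
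\begin{equation}\label{eq:goal}
\Big\langle x\mapsto\sum_{x'\sim_Xx}\min\big(M,d_Y(\psi x,\psi x')\big)^p\Big\rangle\leq C+\delta M^p,
\end{equation}
and the same holds for $\psi^{-1}$ with $X$ and $Y$ exchanged.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with Lie groups of class $s\geq3$. Take $e=\max(e_G,e_H)$, or any small $e>0$ if this maximum is zero. We have $Q\geq1+s(s+1)/2>2s$, so
\[
a:=\frac1e-1\geq\frac1{s-1}>\frac2{Q-2}.
\]
By Proposition \ref{prop:stretched}, Theorem \ref{thm:smoothing} applies to every $p<1+1/e$ close to $1+1/e$. If $s\leq2$, then $\phi$ can be taken to be an isomorphism, and $\psi=\mathrm{id}$ satisfies \eqref{eq:goal}.

Given $\psi$, form a marked graph on $A$. Its red edges $xx'$ are those of $X$, marked by $\iota_G(x')\iota_G(x)^{-1}$. Its blue edges are those of $\psi^{-1}(Y)$, marked by $\iota_H(\psi x')\iota_H(\psi x)^{-1}$. Choose a uniform root in $O_n$. Since $\psi$ has bounded range, $|\psi(O_n)\triangle O_n|=o(|O_n|)$, so $(O_n)$ is F\o lner for both colours.

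The degrees are bounded. The marks are tight for the discrete topology: edges inside cubes of level $k$ carry finitely many marks, and the remaining edges have density $O(2^{-k})$. Let $n\to\infty$ and then $\delta\to0$ along subsequences. We obtain a unimodular random marked graph. Adding independent uniform labels to its vertices yields a measure preserving countable equivalence relation on a standard probability space $Z$, whose classes are copies of this graph \cite[Section 9]{AL}.

By \eqref{eq:goal}, the blue distance from the root to its red neighbours is in $L^p$, and vice versa. In particular, almost every class is connected in each colour. Every red ball is isomorphic to a marked ball of $X$. So multiplying marks along red paths defines a cocycle $c_G(z',z)$, and for each $z$ the sets $F_0c_G(z',z)$ partition $G$. Define
\[
g\cdot(u,z)=(u',z')\quad\text{if}\quad gu=u'c_G(z',z).
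\]
This is a free action of $G$ on $F_0\times Z$, with orbits $F_0\times[z]$. It preserves the product measure because $G$ is unimodular. The blue edges give in the same way an action of $H$ on $F_0^H\times Z$.

Identify $F_0$ with $F_0^H$ by an isomorphism of probability spaces. The two actions now have the same orbits. For fixed $g$, the point $z'$ above is at bounded red distance from $z$. The corresponding element of $H$ has length $\lesssim1+d_{\mathrm{blue}}(z,z')$, which is in $L^p$. The other cocycle is treated symmetrically.

Now let $\Gamma$ and $\Lambda$ be finitely generated, with finite index subgroups $\Gamma_0$ and $\Lambda_0$ that are lattices in $G$ and $H$. Cut a bounded fundamental domain of $\Gamma_0$ into $[\Gamma:\Gamma_0]$ parts of equal volume. Their translates form a partition of $G$, indexed quasi-isometrically by $\Gamma$. Scale the basis so that $F_0$ has the same volume as these parts. By Hall's theorem, the tiles can be matched with parts that they meet. This gives a bijective quasi-isometry $X\to\Gamma$. A suitable choice of the volume factor of $\phi$ gives likewise a bijective quasi-isometry $Y\to\Lambda$. Repeat the argument with these two maps in place of $\iota_G$ and $\iota_H$, and with $\{1\}$ in place of $F_0$ and $F_0^H$.
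\end{proof}

\section{Realising networks at one scale}\label{sec:networks}

In this section and the next, $Q\geq5$, $L\geq1$ and $p\geq q:=2+2/(Q-2)$ are fixed. Let $T$ be a large power of $2$. Let $D$ be a power of $2$ with $D^2\simeq T^{Q-2}/\log^4T$, and put $S=DT$. We write $f\lessapprox g$ for $f\leq(\log S)^Cg$, and $f\approx g$ if also $g\lessapprox f$. Then
\begin{equation}\label{eq:parameters}
D^Q\approx S^{Q-2},\qquad D^{q-1}\approx S,\qquad T^Q\approx S^2.
\end{equation}
Fix a regular graph $X$ and a level $k$. The cubes of levels $k$, $k+\log_2D$ and $k+\log_2S$ are called \emph{cells}, \emph{blocks} and \emph{boxes}. Distances between cubes of one kind are measured in their own graph. For a finitely supported measure $\sigma$, its \emph{energy} is
\[
\cE(\sigma)=\sum_{\sigma(x)>0}\sigma(x)^{1-p}.
\]
Note that $\cE(\sigma+\sigma')\leq\cE(\sigma)+\cE(\sigma')$.

\begin{definition}
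A \emph{network} consists of the following data.
\begin{itemize}
\item For each box $I$, a set $\Lambda_I$ of \emph{labels}: at most $D$ \emph{ordinary} labels and one \emph{bulk} label $\beta_I$.
\item A graph on the set of all labels, in which each $\Lambda_I$ is connected, and so is $\Lambda_I\cup\Lambda_{I'}$ for adjacent boxes $I,I'$.
\item A family of \emph{tubes}. Each tube has a source and a target, which are equal or adjacent ordinary labels of boxes at distance at most $L$. Each label is an end of $\lesssim D$ tubes.
\end{itemize}
A \emph{wire} is a tube together with a \emph{colour} $b\in\{1,\dots,D^{Q-1}\}$. It belongs to its source label and to the box of that label. Labels and wires are the \emph{pieces} of the network.
\end{definition}

Put $N_u=S$ if $u$ is a wire, and $N_u=S^{Q-1}$ if $u$ is an ordinary label.

\begin{proposition}\label{prop:network}
There are $R\lesssim1$ and $\log S\leq K\lessapprox1$ such that the following holds for large $T$. Suppose that the pieces $u$ of a network are given positive masses $m_u$, with total $S^Q$ for each box, such that
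\[
m_u\leq S/K\ \text{ for wires},\qquad KS^{Q-1}\leq m_u\leq K^2S^{Q-1}\ \text{ for ordinary labels}.
\]
Then there are probability measures $\sigma_u$ on the cells, with supports $\Sigma_u$, and cells $h(\lambda,b)\in\Sigma_\lambda$, called \emph{hubs}, for all ordinary labels $\lambda$ and colours $b$, with these properties.
\begin{enumerate}[(a)]
\item $\sum_um_u\sigma_u$ is the counting measure. Each $\Sigma_u$ is connected, and lies in boxes within distance $R$ of the box of $u$.
\item For each cell $x$, the set $\cL(x)$ of labels $\lambda$ with $x\in\Sigma_\lambda$ is connected. Adjacent cells share a label, and any two labels of one box share a cell.
\item If $u$ is a wire of colour $b$ from $\lambda$ to $\lambda'$, then $h(\lambda,b),h(\lambda',b)\in\Sigma_u\subset\Sigma_\lambda$.
\item Wires and ordinary labels satisfy $|\Sigma_u|\lessapprox N_u$ and $\cE(\sigma_u)\lessapprox N_u^pD^{p-q}$. All pieces satisfy $\sigma_u\geq S^{-2Q}$ on $\Sigma_u$.
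\item Let $\mu_I$ be the sum of the $m_u\sigma_u$ over the pieces of $I$. The matrix $(\mu_I(I'))_{I,I'}$ is a nonnegative combination of directed cycles of diameter at most $R$, loops included.
\end{enumerate}
\end{proposition}

\subsection{Tools}
We use the Lov\'asz local lemma and Chernoff's bound \cite{AS} in the following forms.
\begin{itemize}
\item Consider countably many events, each depending on finitely many of a family of independent finite-valued variables. Suppose that, for each event, the probabilities of all events sharing a variable with it sum to at most $1/8$. Then all the events can be avoided simultaneously.
\item A sum of independent variables in $[0,M]$ with mean at most $M'$ exceeds $(M+M')\log^2S$ with probability smaller than any fixed negative power of $S$.
\end{itemize}

By (R1), a ball of radius $t$ contains any number $n\ll t^Q$ of points at mutual distances $\gtrsim tn^{-1/Q}$. We call such a set \emph{spread}. For every vertex $x$ and $0<\alpha<Q$, it satisfies
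\begin{equation}\label{eq:spread}
\sum_z(1+d(x,z))^{-\alpha}\lesssim nt^{-\alpha},
\end{equation}
where the sum runs over the set with one point nearest to $x$ omitted.

\begin{lemma}\label{lem:grid}
There are a constant $C_1$, a cell $o_v$ in each block $v$, and a function $r$ from the cells to $[2,C_1D]$ with two properties. Every cell $x$ other than the $o_v$ has a neighbour $x'$ with $r(x')\geq r(x)+1$. Every ball of radius $t\geq1$ contains $\lesssim t$ cells with $t\leq r<2t$.
\end{lemma}

\begin{proof}
Choose a cell $o_P$ in each cube $P$ consisting of $t^Q$ cells, for $1\leq t\leq D$. If $t<D$, join $o_P$ to the chosen cell of the next larger cube by a geodesic. Its length is less than $C_1t$. Give its vertices the values $C_1t,C_1t+1,\dots$ in order. Give the cells $o_v$ the value $C_1D$, and let $r(x)$ be the largest value given to $x$. The last vertex of each geodesic receives a larger value from the next cube, which proves the first property. For the second, the cells in question lie on boundedly many geodesics of length $\lesssim t$.
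\end{proof}

Since $q<Q-1$, it follows that $\sum_{x\in v}r(x)^q\lesssim D^Q$ for each block $v$.

\subsection{Proof of Proposition \ref{prop:network}}
Fix a constant $C_0$ that is large compared with $C_1$ and the constants of (R1)--(R3). In Steps 1 and 2 we work in the graph of blocks, and \emph{near} means within distance $10C_0$.

\medskip\noindent\emph{Step 1: stations and routes.}
By (R2), each box contains three balls of radius $\simeq T$, at distance $\gtrsim T$ from each other and from the complement of the box. Let $\rho=T^{1/2}$.

In the first ball, choose a spread set of centres, one for each ordinary label. They are at mutual distances $\gtrsim TD^{-1/Q}\gg\rho$. The \emph{station} of a label is a ball about its centre with radius in $[\rho,2\rho]$. By averaging, we choose the radius so that $\lesssim\rho^{Q-1}$ blocks are near its boundary. The \emph{core} of the station is the concentric ball of radius $c\rho$, for a small constant $c$. In the core, choose a spread set of \emph{terminals}, one for each end of a tube at this label.

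In the second ball, choose a spread set of \emph{waypoints}, one for each tube whose source belongs to the box. The ball of radius $T/\log\log T$ at the centre of the third is the \emph{reserve}.

The \emph{route} of a tube consists of two pencils, joining its two terminals to its waypoint. A pencil meets a ball of radius $t$ at distance $d\gg t$ from its ends with probability $\lesssim(t/d)^{Q-1}$, because it then has at least $t$ vertices in the doubled ball. By \eqref{eq:spread}, a route comes near a reserve, or near a station other than those of its ends, with probability $\lesssim o(1)+D(\rho/T)^{Q-1}=o(1)$. The expected number of its blocks near the boundaries of its own stations is $O(1)$. We condition each route not to come near reserves or other stations, and to have $O(1)$ such blocks. This at most doubles all probabilities.

Choose the routes independently. We have
\[
\sum_x(1+d(x,z))^{1-Q}(1+d(x,z'))^{1-Q}\lesssim d(z,z')^{2-Q}.
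\]
So, by \eqref{eq:spread}, the expected number of routes that come near a given route is
\[
\lesssim D\rho^{2-Q}+D^2T^{2-Q}=o(1).
\]
By the local lemma we can fix the routes so that no two come near each other.

\medskip\noindent\emph{Step 2: labelling the blocks.}
In each box, $\lesssim D\rho^Q+D^2T\lesssim T^{Q-1}$ blocks are near a station or a route. Let $T'=T/\log T$, and enumerate a maximal $T'$-separated set of blocks. About each of them in turn, choose a ball with radius in $[T',2T']$. Its \emph{shell} is the set of blocks near its boundary. By averaging over the radius, we arrange that each shell has $\lesssim T^{Q-1}$ blocks, and that $\lessapprox T^{Q-2}$ of these lie in an earlier shell or near a station or route.

Give each block $v$ a label $\ell(v)$ by the first of the following rules that applies.
\begin{itemize}
\item If $v$ lies in a station, take the label of the station.
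\item If $v$ is within distance $C_0$ of a route, take the source of the tube.
\item Take $\beta_I$, where $I$ contains the centre of the first chosen ball containing $v$.
\end{itemize}
The labels of the blocks within distance $C_0/2$ of $v$ are \emph{local} at $v$ and at its cells. A block with at least three local labels lies in two shells, or in a shell and near a station or route, or near both a route and the boundary of a station. Hence:
\begin{equation}\label{eq:counts}
\begin{gathered}
\text{an ordinary label is local at $\lesssim DT+\rho^Q\lessapprox S$ blocks;}\\
\text{each box has $\lessapprox T^{Q-1}$ blocks with at least two local labels;}\\
\text{each box has $\lessapprox T^{Q-2}$ blocks with at least three local labels.}
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 3: interpolating between labels.}
Join any two labels that are local at a common block by a simple path in the label graph, using only labels of boxes at bounded distance. Use the direct edge if there is one. Extend these paths to a common length $N\simeq D$ by waiting at an endpoint. Let $\mathcal K$ be the metric graph with one unit edge for each such pair. Subdivide this edge into $N$ equal parts by \emph{marks} carrying the successive labels of the path.

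Let $\zeta_v$ be independent and uniform in $\{1,\dots,D\}$, where $v$ runs over the blocks. For a cell $x$, let $\xi(x)$ be the vector with coordinates $d(x,v)+\zeta_v$, the distance being measured in the graph of cells. For a vector $\xi$ within sup-distance $C_1D$ of $\xi(x)$, put $\varphi_\alpha=\min\{\xi_v:\ell(v)=\alpha\}$. Let $\varphi_\alpha\leq\varphi_{\alpha'}\leq\varphi_{\alpha''}$ be the three smallest of these numbers, and put
\[
g(\xi)=\min(D,\varphi_{\alpha''}-\varphi_\alpha).
\]
If $g(\xi)>0$, let $\theta(\xi)\in\mathcal K$ be the point at distance
\[
\tfrac12\max\big(0,\,1-(\varphi_{\alpha'}-\varphi_\alpha)/g(\xi)\big)
\]
from $\alpha$ along the edge $\alpha\alpha'$. This point is the midpoint if $\varphi_\alpha=\varphi_{\alpha'}$, and is $\alpha$ if $\varphi_{\alpha'}=\varphi_{\alpha''}$. So $\theta$ is well defined and locally $O(1/g)$-Lipschitz on $\{g>0\}$. Only the $O(1)$ coordinates indexed by blocks within distance $C_0/2$ of the block of $x$ affect $g$ and $\theta$.

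For $1\leq t\leq C_1D$, let $\cL_t(x)$ be the set of labels of the marks at distance less than $1/N$ from
\[
\theta\big(\{\xi:\|\xi-\xi(x)\|_\infty<t,\ g(\xi)>0\}\big).
\]
In the relevant coordinates, $\{g=0\}$ lies in finitely many subspaces of codimension two, so it disconnects no open ball. Therefore
\begin{equation}\label{eq:monotone}
\cL_t(x)\text{ is nonempty and connected},\qquad\cL_t(x)\subset\cL_{t'}(x')\ \text{ if }t'\geq t+d(x,x').
\end{equation}
Write $g(x)=g(\xi(x))$. The Lipschitz bound gives $|\cL_t(x)|\lesssim tD/\max(t,g(x))$.

We now estimate probabilities. If $g(x)\leq s<D$, then three coordinates of $\xi(x)$ with different local labels are within $s$ of each other. For $s\geq1$ this has probability $\lesssim(s/D)^2$. Suppose next that $\lambda\in\cL_t(x)$ is not local at $x$. It is carried by one of $O(1)$ interior marks. So, up to an error $O(t)$, the vector $\xi(x)$ satisfies one of $O(1)$ fixed equations
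\[
\xi_{v'}-\xi_v=cD\quad\text{or}\quad\xi_{v'}-\xi_v=c(\xi_{v''}-\xi_v),\qquad0\leq c\leq1.
\]
This has probability $\lesssim t/D$. For $s\geq t$, the probability that moreover $g(x)\leq s$ is $\lesssim ts/D^2$, since $\xi(x)$ is then $O(t)$-close to a hyperplane and, if $s<D$, also $O(s)$-close to a subspace of codimension two. Summing over dyadic $s\geq t$ and using $2<q<3$, we obtain
\[
\EE\big[1_{\lambda\in\cL_t(x)}|\cL_t(x)|^{q-1}\big]\lesssim t^q\cdot
\begin{cases}
1&\text{if $\lambda$ is local at $x$},\\
0&\text{otherwise, if $x$ has one local label},\\
D^{-1}&\text{otherwise, if $x$ has two local labels},\\
D^{q-3}&\text{in the remaining case}.
\end{cases}
\]

For now, set $\cL(x)=\cL_{r(x)}(x)$ and $\Sigma_\lambda=\{x:\lambda\in\cL(x)\}$. We claim that the $\zeta_v$ can be chosen so that
\begin{equation}\label{eq:size}
\sum_{x\in\Sigma_\lambda}|\cL(x)|^{q-1}\lessapprox S^{Q-1}\quad\text{for every ordinary label }\lambda.
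\end{equation}
By \eqref{eq:counts} and \eqref{eq:parameters}, the expectation of this sum is
\[
\lessapprox D^Q\big(S+T^{Q-1}D^{-1}+T^{Q-2}D^{q-3}\big)\approx S^{Q-1}.
\]
Each block contributes $\lesssim D^{Q+q-1}\approx S^{Q-1}$. The blocks fall into $O(1)$ classes within which these contributions are independent. Each of the sums shares variables with $S^{O(1)}$ others. So Chernoff's bound and the local lemma prove the claim.

\medskip\noindent\emph{Step 4: connecting the supports.}
For each box $I$, choose a connected set $U_I$ of cells, of diameter $\lesssim S$, that contains the cells $o_v$ of all blocks of $I$ and of the adjacent boxes, and one whole block $v_I$ of the reserve of $I$. Using geodesics, we can take $|U_I|\lesssim T^QS+D^Q\lessapprox S^{Q-2}$. Give the cells of $U_I$ all labels of all boxes within distance $R_0$ of $I$, where $R_0$ is a large constant.

The sets $\cL(x)$ stay connected and have size $\lesssim D$. The bound \eqref{eq:size} survives because $S^{Q-2}D^{q-1}\approx S^{Q-1}$. Each $\Sigma_\lambda$ is now connected. Indeed, by Lemma \ref{lem:grid} and \eqref{eq:monotone}, a cell $x$ with $\lambda\in\cL_{r(x)}(x)$ is joined inside $\Sigma_\lambda$ to some $o_v$. This cell lies in the union of the sets $U_I$ that received $\lambda$, and that union is connected. Property (b) also holds, since $r\geq2$.

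\medskip\noindent\emph{Step 5: wires.}
Choose the hubs $h(\lambda,b)$ as a spread set of $D^{Q-1}$ cells in the core of the station of $\lambda$. Let $\mathcal H$ be the set of all hubs, and put
\[
\kappa(x)=1+D(1+d(x,\mathcal H))^{1-Q}.
\]
Let $u$ be a wire of colour $b$ from $\lambda$ to $\lambda'$. Choose a uniform cell in each block of its route. Join $h(\lambda,b)$, these cells and $h(\lambda',b)$, in this order, by pencils in the graph of cells. Let $\Sigma_u$ be the resulting set. It has $\lesssim S$ cells, and because of the waypoint, $\gtrsim S$ of them lie outside the stations and have $\kappa\lesssim1$.

The pencils along the route stay within $O(1)$ blocks of it, and visit a given cell with probability $\lesssim D^{1-Q}$. The pencil from a hub $h$ to a terminal $z$ stays deep inside the station, and visits $x$ with probability
\[
\lesssim(1+d(x,h))^{1-Q}+(D+d(x,z))^{1-Q}.
\]
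The routes are separated and $D\rho^{1-Q}\leq1$. So \eqref{eq:spread} shows that the expected number of wires through $x$ is $\lesssim\kappa(x)$. Moreover, since $(Q-1)(q-1)>Q$,
\[
\EE\sum_{x\in\Sigma_u}\kappa(x)^{q-1}\lesssim S+D^{q-1}\sum_{h,h'}\big(D^{1-Q}+(1+d(h,h'))^{1-Q}\big)\lessapprox S.
\]
Here $h$ runs over the two end hubs of $u$, and $h'$ over all hubs of its two stations. Condition each wire on this sum being at most twice its mean, and choose the wires independently. By Chernoff's bound and the local lemma, we can fix them so that every cell $x$ lies on $\lessapprox\kappa(x)$ wires.

Add the source label of each wire to its cells. This gives (c). A cell of a wire from $\lambda$ to $\lambda'$ has $\cL_{r(x)}(x)\subset\{\lambda,\lambda'\}$, so $\cL(x)$ stays connected. The set $\Sigma_\lambda$ stays connected because it already contained its hubs. We now have $|\cL(x)|\lessapprox D$ everywhere, and $|\cL(x)|\lessapprox\kappa(x)$ on wire cells outside the sets $U_I$. Each label is an end of $\lesssim D^Q$ wires, and $D^QS\approx S^{Q-1}$, so \eqref{eq:size} still holds.

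Let $\sigma_u$ be the probability measure on $\Sigma_u$ proportional to $1/\kappa$. Then $\sigma_u\simeq1/(S\kappa)$, and (d) holds for wires because $\kappa\leq1+D$. If $K$ is a large enough power of $\log S$, the measures $m_u\sigma_u$ of the wires use at most half of the unit mass of each cell.

\medskip\noindent\emph{Step 6: adjusting the masses.}
Let each cell share its remaining mass equally among its labels. We correct the totals by \emph{transfers} inside the reserves. Note that the reserve of $I$ meets no wire, and that $\cL_t(x)=\{\beta_I\}$ there.

Let $\lambda_0,\dots,\lambda_n=\beta_I$ be a simple path among the labels of $I$ and one adjacent box. Let $V$ be an integer with $S^{Q-1}\leq V\lesssim S^Q/\log S$. Take an unused ball of radius $CV^{1/Q}$ in the reserve of $I$, and enumerate the cells from its centre as in (R4). Among the first $4V$ cells, passing to a neighbour changes the rank by at most an integer $w\simeq V^{1-1/Q}$. Note that $Dw=o(V)$. For an integer $j\in[-nw,3V]$, define
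\[
F(x)=\lambda_i,\quad\text{where $i$ is $\lceil(\mathrm{rank}(x)-j)/w\rceil$ truncated to $[0,n]$}.
\]
In the ball, replace $\cL_t(x)$ by $F(B(x,t))$, and update $\cL(x)$ and the shares. This preserves \eqref{eq:monotone}, and hence all the connectedness properties.

The $3t$-neighbourhood of $F^{-1}(\lambda_i)$ has $\lesssim tw$ cells for $0<i<n$. By Lemma \ref{lem:grid}, the sum in \eqref{eq:size} for such a label therefore grows by $\lesssim\sum_ttw\,t^{1-Q}t^{q-1}\lesssim w$, where $t$ is dyadic. For $\lambda_0$ it grows by $\lesssim V$.

For $j=-nw$ nothing has changed, and for $j=3V$ the label $\lambda_0$ has gained mass at least $V$. Increasing $j$ by one changes $F$ at no more than $n$ cells, and so changes $\cL$ at $\lesssim D^2$ cells. We can thus add any prescribed amount in $[0,V]$ to the mass of $\lambda_0$, with an excess $O(D^2)$. The same is true of the total mass of the labels of the adjacent box, if $\lambda_0$ belongs to that box. We return the excess from $\lambda_0$ to $\beta_I$ uniformly on the block $v_I$, where $\lambda_0$ has mass $\gtrsim D^{Q-1}\gg D^2$. The transfer is then exact.

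We make two rounds of transfers. At the start, $\mu_I(I')\lesssim S^Q/\log S$ for $I\neq I'$. Indeed, $\beta_I$ is local only within $O(T')$ blocks of $I$, so (R2) applies, and all other contributions are $\lessapprox DS^{Q-1}$. Whenever $\mu_I(I')>0$, close the arrow $I\to I'$ to a cycle by a shortest path of adjacent boxes from $I'$ to $I$, and give this cycle the weight $\mu_I(I')$. For adjacent boxes $I''$ and $I$, increase $\mu_{I''}(I)$ by the total weight of the closing paths that use $I''\to I$. This takes one transfer in $I$, with $\lambda_0=\beta_{I''}$. Now (e) holds, and the sums in \eqref{eq:size} have grown by $O(S^{Q-1})$.

In the second round, treat the ordinary labels $\lambda$ of $I$ in order of decreasing distance from $\beta_I$ in $\Lambda_I$. Use a geodesic in $\Lambda_I$ and $V=\lceil K^2S^{Q-1}\rceil$. These transfers change neither the matrix in (e) nor the masses of labels already treated. Since $Dw\leq S^{Q-1}$ for large $T$, the bound \eqref{eq:size} holds for $\lambda$ before its own transfer, with constants independent of $K$. For $K$ large enough its mass is then less than $m_\lambda$, and we raise it to exactly $m_\lambda$.

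In each box we have used $O(1)$ balls of radius $\lesssim S/(\log S)^{1/Q}$ and at most $D$ balls of radius $\lessapprox S^{1-1/Q}$. They fit disjointly in the reserve. By (e), each $\mu_I$ has total mass $S^Q$, so the bulk labels also have the prescribed masses. Let $\sigma_\lambda$ be the normalised mass distribution of $\lambda$. Each label has mass at least $1/(4|\cL(x)|)$ at each of its cells $x$. So (d) follows from \eqref{eq:size} and $|\cL(x)|\lessapprox D$. \qed

\section{Refining plans}\label{sec:plans}

Let $X$ and $Y$ be regular graphs on $A$. A \emph{plan} of level $k$ is a doubly stochastic matrix $\pi$ on $A_k\times A_k$, of bounded range, whose nonzero entries are bounded away from zero. Rows are indexed by $X_k$ and columns by $Y_k$. The \emph{fibre} $\pi[x]\subset Y_k$ of $x\in X_k$ is the support of its row. Fibres of vertices of $Y_k$ are defined by columns.

A set is \emph{$L$-connected} if any two of its points are joined in it by a chain with steps of length at most $L$. An edge of $X_k$ or $Y_k$ is \emph{sound} if the fibres of its two ends, and their union, are $L$-connected. For the identity plan, the sound edges are those that are not stretched. Put
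\[
E(\pi)=\big\langle x\mapsto\cE(\pi(x,\cdot))-1\big\rangle.
\]
This number is nonnegative and vanishes for the identity. Since $\pi$ has bounded range, columns give the same value.

We keep the notation of Section \ref{sec:networks}. Constants $c_S,C_S>0$ may depend on $S$, but not on the level or the plan.

\subsection{Refining everywhere}

\begin{lemma}\label{lem:refine}
Let $\pi$ be a plan on boxes and $W$ a set of boxes. There is a plan $\pi'=\sum_{I,J}\pi'_{IJ}$ on cells, the sum running over the support of $\pi$, with these properties.
\begin{enumerate}[(i)]
\item The marginals of $\pi'_{IJ}$ lie in boxes within distance $R$ of $I$ in $X$, and of $J$ in $Y$. The $X$-marginals $\mu_I$ of $\sum_J\pi'_{IJ}$ satisfy Proposition \ref{prop:network}(e), and so do the $Y$-marginals $\mu'_J$ of $\sum_I\pi'_{IJ}$.
\item Every unsound edge of $\pi'$ lies within $O(1)$ boxes of an unsound edge of $\pi$ on the same side.
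\item $\big\langle I\mapsto1_W(I)\sum_J\cE(\pi'_{IJ})\big\rangle\leq S^{Q+p-2}(\log S)^CE(\pi)+C_S\langle W\rangle$.
\item If $\pi$ is the identity within distance $L$ of $I$, the nonzero entries of $\pi'_{II}$ are at least $c_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The networks.} Split each pair $(I,J)$ in the support of $\pi$ into $\lceil D\pi(I,J)\rceil$ \emph{atoms} $\omega$ of equal weight $\pi(\omega)\leq1/D$, and join these atoms in a path. Join the first atoms of $(I,J)$ and $(I',J')$ when $d_X(I,I')\leq L$ and $d_Y(J,J')\leq L$. Add a loop at every atom. This defines a graph $\Omega$ of bounded degree. For a directed edge $\epsilon=(\omega,\omega')$, put $\pi(\epsilon)=\min(\pi(\omega),\pi(\omega'))$.

Partition the atoms of each row $I$ into sets of weight in $[1/D,C/D]$. These sets are the ordinary $X$-labels of $I$. If $\pi[I]$ is $L$-connected, we take them connected in $\Omega$. To do so, repeatedly cut from a rooted spanning tree a minimal full subtree of weight at least $1/D$, and merge what is left with an adjacent part. Define ordinary $Y$-labels from the columns in the same way. Write $\lambda(\omega)$ and $\nu(\omega)$ for the two labels containing $\omega$.

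For $t\in\{1,D\}$, there is an integer-valued function $n_t\geq0$ on $\Omega$ whose sum over any label, row or column differs by less than $1$ from that of $t\pi$. Indeed, the incidence matrix of a union of two laminar families is totally unimodular \cite[Chapter 41]{Sch}, and the infinite case follows by compactness. Thus each row and each column contains exactly one atom with $n_1=1$, and each label $\lambda$ has $1\leq n_D(\lambda)\lesssim1$.

Two ordinary $X$-labels are adjacent if an edge of $\Omega$ joins them. The bulk label $\beta_I$ is adjacent to the label containing the atom of row $I$ with $n_1=1$. Add further edges where they are needed to make $\Lambda_I$ and $\Lambda_I\cup\Lambda_{I'}$ connected. Such edges are needed only at unsound edges of $\pi$.

Let $\pi(\lambda,\lambda')$ be the total weight of the directed edges of $\Omega$ from $\lambda$ to $\lambda'$. Create
\[
n(\lambda,\lambda')=\lceil D^2\pi(\lambda,\lambda')\rceil
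\]
tubes from $\lambda$ to $\lambda'$. Each ordinary label is an end of $\lesssim D$ tubes and, because of the loops, the source of at least $D$. Do the same for $Y$.

\smallskip\noindent\emph{The links.} A \emph{link} consists of an $X$-piece, a $Y$-piece and a mass. Let $\eta=K^{-2}$, and give each box $I$ an independent uniform colour $b(I)$. For each directed edge $\epsilon=(\omega,\omega')$, write $\lambda=\lambda(\omega)$, $\nu=\nu(\omega)$ and $\nu'=\nu(\omega')$. Attach the following links to $\omega$.
\begin{enumerate}[(1)]
\item Assign the $X$-tubes with source $\lambda$ as evenly as possible to the $Y$-tubes from $\nu$ to $\nu'$. For each assigned pair and each colour, link the two wires of that colour, with mass $\eta\pi(\epsilon)DS$.
\item For each box $I'$ within distance $L$ of the box of $\lambda$, choose independently a uniform tube from $\nu$ to $\nu'$. Link $\lambda$ to the wire $v$ of this tube with colour $b(I')$. The mass is $\eta c(\epsilon)D^{Q+1}S/\ld(v)$, where
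\[
c(\epsilon)=\min(\pi(\epsilon),D^{-Q-2}),\qquad\ld(v)=1+D^{Q+1}\sum c(\epsilon'),
\]
and the sum runs over all links of this type that use $v$.
\end{enumerate}
Add the same links with $X$ and $Y$ exchanged.

Each wire receives total mass $\lesssim\eta S$. For an $X$-wire in (1), this holds because $\lambda$ has weight $\lesssim1/D$. A $Y$-wire in (1) receives $\lesssim\eta\pi(\nu,\nu')DS\cdot D/n(\nu,\nu')\leq\eta S$. For (2) it follows from the definition of $\ld$.

Put $M_0=\eta D^{Q+1}S\leq DS^{Q-1}$. The links attached to $\omega$ have total mass at most $C_2M_0\pi(\omega)$, for a constant $C_2$. Those of type (1) that come from the loop at $\omega$ have total mass at least $M_0\pi(\omega)$. Multiply the latter by a factor in $[1,C_2]$, so that the total becomes exactly $C_2M_0\pi(\omega)$. Then attach two more kinds of links to $\omega$.
\begin{enumerate}[(1),start=3]
\item Link $\lambda(\omega)$ to $\nu(\omega)$ with mass $(n_1+n_D)(\omega)KS^{Q-1}$, if this is positive.
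\item If $n_1(\omega)=1$ and $\omega$ lies over $(I,J)$, link $\beta_I$ to $\beta_J$ with mass $S^Q-C_2M_0-(D+1)KS^{Q-1}$.
\end{enumerate}

Let $m_u$ be the total mass of the links that use $u$. These masses satisfy the hypotheses of Proposition \ref{prop:network} on both sides. We obtain measures $\sigma_u$ and hubs.

For a link $(u,v)$ of mass $m$, the marginals of the measure
\[
(x,y)\mapsto\min\big(\sigma_u(x)/|\Sigma_v|,\ \sigma_v(y)/|\Sigma_u|\big)
\]
are at most $\sigma_u$ and $\sigma_v$. Enlarge it to a coupling of $\sigma_u$ and $\sigma_v$, and multiply by $m$. The result has support $\Sigma_u\times\Sigma_v$. If $u$ and $v$ are not bulk labels, then by (d) its energy is at most
\begin{equation}\label{eq:link}
m^{1-p}\big(|\Sigma_v|^p\cE(\sigma_u)+|\Sigma_u|^p\cE(\sigma_v)\big)\lessapprox m^{1-p}(N_uN_v)^pD^{p-q}.
\end{equation}
Let $\pi'_{IJ}$ be the sum of these measures over the links attached to atoms over $(I,J)$. By (a), $\pi'$ is doubly stochastic. Property (i) is clear. Since $\ld\leq C_S$, the last part of (d) shows that $\pi'$ is a plan and that (iv) holds.

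\smallskip\noindent\emph{Soundness.} Let $x$ be an $X$-cell that is not within $O(1)$ boxes of an unsound $X$-edge of $\pi$. Its fibre is the union of the sets $\Sigma_v$ over the links $(u,v)$ with $x\in\Sigma_u$. By (c), each such $u$ is either a label $\lambda\in\cL(x)$ or a wire belonging to one. Let $\Phi_\lambda$ be the part of the fibre that comes from $\lambda$ and its wires.

Let $\lambda$ be ordinary. Let $u$ be one of its wires, of colour $b$, or let $u=\lambda$ and let $b$ be one of the colours $b(I')$ in (2). For every edge $(\omega,\omega')$ with $\omega\in\lambda$, the piece $u$ is linked to a wire containing $h(\nu(\omega),b)$ and $h(\nu(\omega'),b)$. Since $\lambda$ is connected in $\Omega$, these wires form a connected set, which we call a \emph{thread}.

Every set $\Sigma_v$ that contributes to $\Phi_\lambda$ contains a hub $h(\nu(\omega),b)$ lying on a thread in $\Phi_\lambda$. Also, $\lambda$ has a link of type (3), and its set $\Sigma_{\nu(\omega)}$ meets all these threads. Hence $\Phi_\lambda$ is connected.

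If ordinary labels $\lambda,\lambda'\in\cL(x)$ are joined by an edge $(\omega,\omega')$, they have threads of a common colour $b$, and both threads contain $h(\nu(\omega'),b)$. For a bulk label, $\Phi_{\beta_I}=\Sigma_{\beta_J}$ is connected. By (b) it meets $\Sigma_{\nu(\omega)}$, where $\omega$ is the atom of row $I$ with $n_1=1$, and $\nu(\omega)$ is linked to the neighbour $\lambda(\omega)$ of $\beta_I$.

Since $\cL(x)$ is connected, so is $\pi'[x]$. Adjacent cells share a label, so their fibres meet. This proves (ii) for $X$, and the argument for $Y$ is the same.

\smallskip\noindent\emph{Energy.} An edge $\epsilon$ gives $\lesssim D^Q$ links of type (1). By \eqref{eq:link} and \eqref{eq:parameters}, their total energy is
\[
\lessapprox D^Q(\pi(\epsilon)DS)^{1-p}S^{2p}D^{p-q}\approx S^{Q+p-2}\pi(\epsilon)^{1-p}.
\]
It gives $O(1)$ links of type (2), each of energy
\[
\lessapprox\big(c(\epsilon)D^{Q+1}S/\ld(v)\big)^{1-p}S^{Qp}D^{p-q}\approx S^{Q+p-2}c(\epsilon)^{1-p}\ld(v)^{p-1}.
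\]
Links of types (3) and (4) contribute at most $C_S$ per box.

Fix a wire $v$ from $\nu$ to $\nu'$, and group the terms of $\ld(v)-1$ according to the box $I'$. The groups are independent. Each involves $O(D)$ edges, so it contributes $O(1)$. The mean of $\ld(v)-1$ is $\lesssim D^2\pi(\nu,\nu')/n(\nu,\nu')\leq1$. So the $(p-1)$-th moment of $\ld(v)$ is $O(1)$, even after conditioning on one group.

Finally, $c(\epsilon)^{1-p}\leq\pi(\omega)^{1-p}+\pi(\omega')^{1-p}$, except on at most $C_S$ edges per box, where it is at most $C_S$. Splitting pairs into atoms adds at most $C_S$ per box to the energy. Hence (iii) holds with our bounds for the energies replaced by their expectations. For fixed $\pi$, these bounds form a bounded family of random variables, indexed by the boxes, with a dependency graph of bounded degree. By Chebyshev's inequality and the Borel--Cantelli lemma on the sets $O_n$, (iii) holds almost surely.
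\end{proof}

\subsection{Refining only where needed}

\begin{proposition}\label{prop:step}
Let $\pi$ be a plan on boxes that is the identity outside a set $W_0$. Suppose that $W_0$ contains the ends of all stretched edges between boxes or between cells. Then there is a plan $\hat\pi$ on cells that is the identity outside a bounded $X$-neighbourhood of $W_0$ in the graph of boxes, satisfies Lemma \ref{lem:refine}(ii), and has
\[
E(\hat\pi)\leq S^{p-2}(\log S)^CE(\pi)+C_S\langle W_0\rangle.
\]
\end{proposition}

\begin{proof}
Choose constants $R_1\ll R_2\ll\dots\ll R_5$, with $R_1$ large compared with $R$ and $L$. Let $W$ be the $R_5$-neighbourhood of $W_0$ in $X$, and $\partial W$ the set of boxes at distance exactly $R_5$ from $W_0$. Let $\pi'$ be given by Lemma \ref{lem:refine}.

Within $R_5/2$ boxes of $\partial W$, no edge is stretched and $\pi$ is the identity. In this region the two metrics are comparable at all distances used below, all edges are sound for $\pi'$, and its nonzero entries are at least $c_S$. Let $Z$ and $Z^+$ be the sets of cells within $X$-distance $R_1S$ and $R_4S$ of $\partial W$.

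\smallskip\noindent\emph{Cutting.} Consider each cycle in (e) that avoids $W$, and let $c$ be its weight. For each of its arrows $I\to I'$, remove from $\mu_I$ a part of mass $c$ located in $I'$, and add it to $\mu_{I'}$. The total masses and the sum of the $\mu_I$ do not change. If $I$ is at distance more than $R$ from $W$, then $\mu_I$ is now supported in $I$, so it is the counting measure of $I$. Treat the measures $\mu'_I$ in the same way.

For $I\notin W$, replace $\pi'_{II}$ by the identity on $I$ if both new marginals are the counting measure of $I$, and by $S^{-Q}\mu_I\otimes\mu'_I$ otherwise. We obtain a doubly stochastic matrix $\pi^1$. Except deep inside $Z$, its rows and columns are those of $\pi'$ inside $W$ and those of the identity outside $W$.

Let $P$ be a symmetric stochastic matrix whose off-diagonal entries equal a small constant on the $X$-edges inside $Z^+$ and vanish elsewhere. Put $\pi^2=P\pi^1$. This adds neighbouring fibres to a row fibre, and neighbouring cells to a column fibre. So in our region, all edges that avoid $Z$ remain sound. Call an entry \emph{heavy} if it is at least $c_S$. Every row and column in $Z^+$ has a heavy entry, and adjacent rows in $Z^+$ have heavy entries in a common column.

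\smallskip\noindent\emph{Repairing.} For $z\in Z$, put
\[
C_z=B_Y(z,R_2S),\qquad B_z=B_X(z,R_3S),\qquad B_z'=\bigcup_{x\in B_z}\pi^2[x]\ \cup\bigcup_{z'\in B_z\cap Z}C_{z'}.
\]
We add all pairs $(x,y)\in B_z\times B'_z$ to the support, as follows. Choose $x_0$ with $(x_0,y)$ heavy, and a geodesic $x_0,\dots,x_n=x$. Choose $y_i$ with $(x_{i-1},y_i)$ and $(x_i,y_i)$ heavy. The signed matrix
\[
\delta_{x,y}-\delta_{x_0,y}+\sum_{i=1}^n(\delta_{x_{i-1},y_i}-\delta_{x_i,y_i})
\]
has zero row and column sums. Each entry occurs in at most $C_S$ such matrices. Adding all of them with a small coefficient depending on $S$ gives a plan $\hat\pi$. Its support is that of $\pi^2$ together with the sets $B_z\times B'_z$, and its nonzero entries in the rows of $Z^+$ are bounded below in terms of $S$. The energy bound now follows from Lemma \ref{lem:refine}(iii), since a box has $S^Q$ cells.

It remains to check soundness. The ball $C_{z'}$ contains the row fibres of $z'$ and of its neighbours, so each $B'_z$ is $L$-connected. If $x\in B_z$, then $B'_z\supset\pi^2[x]$. Hence every modified row fibre is $L$-connected.

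Now let $y\in B'_z$. One possibility is that $B_z$ meets $\pi^2[y]$. Otherwise $y\in C_{z'}$ for some $z'\in B_z\cap Z$. Then the new fibre of $y$ contains $B_{z'}$, which meets $B_z$ and contains $\pi^2[y]$. Moreover $\pi^2[y]$ is $L$-connected if $y\notin Z$, and lies in $B_y\subset\hat\pi[y]$ if $y\in Z$. So every modified column fibre is $L$-connected too.

It follows that sound edges stay sound. For an edge with an end $z\in Z$, both fibres contain $B'_z$ if it is an $X$-edge, and $B_z$ if it is a $Y$-edge. So these edges are sound as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
Choose $T$ so large that $\vartheta:=S^{p-2}(\log S)^C<S^a$, with $C$ as in Proposition \ref{prop:step}. Put $k_j=j\log_2S$. Fix a large $m$, and let $\pi_m$ be the identity plan of level $k_m$. Apply the proposition repeatedly to obtain plans $\pi_{m-1},\dots,\pi_0$. In passing from $\pi_j$ to $\pi_{j-1}$, take for $W_0$ the smallest admissible set $W^{(j)}$.

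The radii of the successive neighbourhoods form a geometric series. So $W^{(j)}$ lies in the union, over $i\geq j-1$, of the $C_S$-neighbourhoods of $\Str_{k_i}$ in $X_{k_i}$. Hence $\langle W^{(j)}\rangle\leq C_SS^{-aj}$, and
\[
E(\pi_0)\leq C_S\sum_{j\geq1}\vartheta^{j-1}S^{-aj}.
\]
This bound is finite and independent of $m$. In the same way, on either side the unsound edges of $\pi_0$ lie within $O(1)$ cubes of level $k_m$ of $\Str_{k_m}$. Their ends therefore have density $\lesssim S^{-am}$.

By Hall's theorem, the support of $\pi_0$ contains the graph of a bijection $\psi$. For a sound $X$-edge $xx'$,
\[
d_Y(\psi x,\psi x')\leq L\big(|\pi_0[x]|+|\pi_0[x']|\big),
\]
and convexity gives $|\pi_0[x]|^p\leq\cE(\pi_0(x,\cdot))$. For large $m$ this proves \eqref{eq:goal}. Columns give the bound for $\psi^{-1}$.
\end{proof}

\section{An obstruction at the critical exponent}\label{sec:obstruction}

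We write $\delta_r$ for Carnot dilations. We use Cantrell's theorem \cite{Can} in the form given for Lie groups in \cite[Proposition 9.2]{DLT}. Let $\alpha$ be the cocycle from $G$ to $H$ of an ergodic $L^1$ ME of simply connected nilpotent Lie groups. Identify each group with its Carnot group by a choice of complements. Then there is a bilipschitz, hence graded, isomorphism $\Phi\colon\gr(G)\to\gr(H)$ such that
\[
\delta_{1/r}g_r\to g\quad\text{implies}\quad\delta_{1/r}\alpha(g_r,\cdot)\to\Phi(g)\text{ in probability}.
\]

Fix $2\leq i<j$. Let $F$ be a Carnot group of class $j$ with two generators. Suppose that $F/\gamma_{k+1}(F)$ is free $k$-step nilpotent for some $k>j/i$. Equip $F$ with a Carnot--Carath\'eodory metric.

\begin{lemma}\label{lem:loops}
Let $\theta$ be a smooth compactly supported $1$-form on $F$. Every closed horizontal curve $\gamma$ of length $\ell$ satisfies $|\int_\gamma\theta|\leq C_\theta\min(\ell,\ell^{k+1})$.
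\end{lemma}

\begin{proof}
The first bound is clear. On horizontal vectors, $\theta=f_1dx_1+f_2dx_2$, where $x_1,x_2$ are the coordinates of the abelianisation. Let $X_1,X_2$ be the dual horizontal fields. Substitute $f(\gamma(t))=f(\gamma(0))+\sum_a\int_0^tX_af\,dx_a$ into the integral $k$ times. This writes $\int_\gamma\theta$ as a linear combination of iterated integrals of $dx_1,dx_2$ of orders $1$ to $k$, plus a remainder $O(\ell^{k+1})$. These iterated integrals vanish, because $\gamma$ is closed in the free $k$-step quotient \cite{Che}.
\end{proof}

Let $G$ be obtained from $F\times L_{i+1}$ by identifying the centre of $L_{i+1}$ with a line in $\gamma_j(F)$. Then $\gr(G)=F\times L_i$, where $L_2=\mathbb R^2$. For the natural complements, the only iterated brackets with a component of higher degree have total degree $i$ and lie in $V_j$. So $e_G\leq i/j$.

\begin{proposition}\label{prop:obstruction}
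The groups $G$ and $\gr(G)$ are not $L^p$ ME for $p=1+j/i$.
\end{proposition}

\begin{proof}
Suppose they are. Passing to an ergodic component, let $\alpha$ and $\Phi$ be as above. Let $f(g)\in F$ be the first component of $\alpha(g,\cdot)$. By the cocycle identity, the law of $d(f(g),f(sg))$ depends only on $s$, and it has a finite $p$-th moment.

Let $\Psi\colon F\to F$ be the first component of $\Phi|_F$. Since $\gamma_j(\gr(G))=\gamma_j(F)$, the image of $\Psi$ is not abelian. As $\Psi$ is graded and $F$ has two generators, $\Psi$ is an automorphism.

Let $x,y$ be horizontal generators of $F$. Choose a simple cycle $c$ in the Cayley graph of the subgroup they generate, and draw its edges as horizontal segments. These segments lift edges of the square grid, so $c$ is a simple closed curve in $F$. Choose $\theta$ as in Lemma \ref{lem:loops} with $\int_{\Psi(c)}\theta=1$.

Let $u,v$ be horizontal generators of $L_{i+1}$ such that the commutator $z=[u,\dots,u,v]$ with $i$ entries is nontrivial. Fix an integer $N$ so large that $\Psi(z^{N^i}c)$ misses the support of $\theta$. For an integer $n\to\infty$, put $r=n^i$ and $R=Nn^j$. Then
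\[
z^{R^i}=\delta_r(z^{N^i}),\qquad rR=Nr^p.
\]
The word $[u^R,\dots,u^R,v^R]$ gives a path of length $\lesssim R$ from $1$ to $z^{R^i}$. Since $F$ and $L_{i+1}$ commute, the product of this path with the edge loop $\delta_rc$ is a cylinder of $\lesssim r^p$ unit squares. Its boundary consists of $\delta_rc$ and $\delta_r(z^{N^i}c)$.

Extend $f$ to edges by geodesics. For an edge loop $\gamma$, let $J_r(\gamma)$ be the integral of $\theta$ over $\delta_{1/r}f(\gamma)$. The perimeter $\ell$ of the image of a unit square has one of finitely many laws, each with a finite $p$-th moment. Summing over the squares and using Lemma \ref{lem:loops}, we get
\begin{equation}\label{eq:cylinder}
\EE\big|J_r(\delta_rc)-J_r(\delta_r(z^{N^i}c))\big|\lesssim\max_\ell\ \EE\big[r^p\min(\ell/r,(\ell/r)^{k+1})\big]\longrightarrow0.
\end{equation}
Indeed $1<p<k+1$, so the last integrand is at most $\ell^p$ and tends to zero pointwise.

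We claim that $J_r(\delta_rc')\to\int_{\Psi(c')}\theta$ in probability, for $c'=c$ and for $c'=z^{N^i}c$. Cut $\delta_rc'$ into $m$ edge paths of nearly equal length. Their images under $\delta_{1/r}f$ have lengths of $L^p$ norm $\lesssim1/m$. By Cantrell's theorem, their endpoints converge in probability to those of the corresponding arcs of $\Psi(c')$. Close up each image with its arc and two short geodesics, and apply Lemma \ref{lem:loops} with the bound $\min(\ell,\ell^{k+1})\leq\ell^p$. The difference of the two integrals is then bounded by a variable of mean $\lesssim m^{1-p}$, plus a term that tends to zero in probability as $n\to\infty$. Letting $m\to\infty$ proves the claim.

The two limits are $1$ and $0$, which contradicts \eqref{eq:cylinder}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take for $F$ the free $j$-step nilpotent group on two generators, with $k=j$. If $j<2i$, we may instead take $F=L_{j+1}$ and $k=2$. Theorem \ref{thm:main} gives (3)$\Rightarrow$(1), and Proposition \ref{prop:obstruction} gives (2)$\Rightarrow$(3). Together they also force $e_G=i/j$.

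If the centres are identified rationally, both groups have lattices. Theorem \ref{thm:main} applies to these lattices. So does the obstruction, because a cocompact lattice is $L^\infty$ ME to the ambient group and $L^p$ ME is transitive for $p\geq1$.
\end{proof}

\section{Questions}\label{sec:questions}

Our exponent is optimal as a function of Cornulier's constants, and as a function of the class. We have matched it by an upper bound only for the groups of Section \ref{sec:obstruction}, and other groups may do better.

\begin{question}
For which simply connected nilpotent Lie groups $G$ is $1+1/e_G$ the supremum of the $p$ such that $G$ and $\gr(G)$ are $L^p$ OE? Is this supremum finite whenever $G$ is not Carnot?
\end{question}

It is asked in \cite[Section 10]{DLT} whether the thresholds for ME and OE always agree. They do for the groups of Theorem \ref{thm:sharp}. Our refinement controls only connectedness of fibres, and so does not treat singularities of codimension greater than two.

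\begin{question}
If two simply connected nilpotent Lie groups are $L^p$ ME, are they $L^{p'}$ OE for all $p'<p$?
\end{question}

\end{document}
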